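\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{property}{Property}
\newcommand{\Friction}{\textsc{Friction}}
\newcommand{\Center}{\textsc{Center}}
\newcommand{\Jump}{\textsc{Jump}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title{A Faster Strongly Polynomial Algorithm for\\ Real-Weighted Matching in General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm that finds a minimum cost perfect matching in a general graph with arbitrary \emph{real} edge costs in $m^{1+o(1)}\sqrt n$ expected time, where $m$ and $n$ count edges and vertices. It accesses the costs only through additions, subtractions, halvings, and comparisons. The best earlier bound for real costs is Gabow's $O(mn+n^2\log n)$, from 1990. Up to the factor $m^{o(1)}$, the new bound equals that of the scaling algorithms, which need integer costs and slow down as those integers grow.
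\end{abstract}

\section{Introduction}

Edmonds' algorithm for weighted matching~\cite{Ed65} is \emph{strongly} polynomial: its operation count depends on the graph and not on the weights. Twenty-five years of work on its implementation~\cite{Lawler,GMG,GGS} ended with Gabow's bound of $O(mn+n^2\log n)$~\cite{G90}. For integer weights of magnitude at most $N$, scaling does better~\cite{G85,GT91}, and Duan, Pettie, and Su~\cite{DPS} reached $O(m\sqrt n\log(nN))$. Scaling says nothing about real weights, however, and loses its advantage once $\log N$ exceeds about $\sqrt n$, as it does when the weights encode a lexicographic order. Table~\ref{tab} lists these results. Two neighboring problems were recently solved in almost linear time: cardinality matching~\cite{OAI} and directed shortest paths with negative real lengths~\cite{HLLZ}.

In this paper we close the polynomial gap between Gabow's bound and the scaling bound.

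\begin{theorem}\label{thm:main}
A minimum cost perfect matching in a graph with real edge costs can be found in $m^{1+o(1)}\sqrt n$ expected time.
\end{theorem}

The proof uses the cardinality matching algorithm of the preprint~\cite{OAI} and the min-ratio cut structure of~\cite{Dual} as black boxes. By the standard reductions, the same bound holds for maximum weight matching, and the bound $m^{3/2+o(1)}$ holds for minimum $T$-joins and for shortest paths in undirected graphs with conservative real lengths.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|}\hline
Authors & Time & Weights\\\hline
Edmonds~\cite{Ed65} & $mn^2$ & real\\
Gabow; Lawler (see~\cite{Lawler}) & $n^3$ & real\\
Galil, Micali \& Gabow~\cite{GMG} & $mn\log n$ & real\\
Gabow, Galil \& Spencer~\cite{GGS} & $mn\log\log\log_{2+m/n}n+n^2\log n$ & real\\
Gabow~\cite{G90} & $mn+n^2\log n$ & real\\\hline
Gabow~\cite{G85} & $mn^{3/4}\log N$ & integer\\
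Gabow \& Tarjan~\cite{GT91} & $m\sqrt{n\alpha(m,n)\log n}\,\log(nN)$ & integer\\
Duan, Pettie \& Su~\cite{DPS} & $m\sqrt n\log(nN)$ & integer\\\hline
\textbf{new} & $m^{1+o(1)}\sqrt n$ \ (expected) & real\\\hline
\end{tabular}
\caption{Weighted perfect matching in general graphs.}\label{tab}
\end{table}

\subsection{Terminology}
We are given $G=(V,E)$ and $c:E\to\mathbb R$, and we assume that $G$ has a perfect matching. The edges with exactly one end in $S$ form $\delta(S)$. We write $s^+=\max\{s,0\}$ and $\norm{h}_w=\sum_e w_e|h_e|$. The machine is a randomized word RAM that can also add, subtract, halve, and compare reals in unit time. Every real we compute is a linear form in the costs with dyadic coefficients of polynomial length, so on rational inputs all numbers have polynomial size.

\subsection{Dual Ascent with Friction}
One Edmonds search enlarges the matching by one edge in near-linear time. It therefore suffices, as in~\cite{DPS}, to find duals under which all but $O(\sqrt n)$ vertices can be matched. Scaling algorithms get there by arguing that each free vertex has absorbed many \emph{units} of dual adjustment. Real weights have no unit, so we need another measure of progress.

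We alternate between contracting blossoms and solving a linear program, as in the cutting plane method of Chandrasekaran, V\'egh, and Vempala~\cite{CVV}, which takes $O(n\log n)$ rounds. Our program is the dual of a flow problem, and it can dissolve any number of nested blossoms at once. It also charges a \emph{friction} of $|S|/\sqrt n$ for each unit by which the dual of $S$ is raised. Friction is the dual form of the size-proportional Hall surplus maintained in~\cite{OAI} for unweighted graphs. We show that each round shrinks a regularized Tutte--Berge deficiency by a factor $1+1/\sqrt n$, whatever the costs are.

This reduces the problem to $O(\sqrt n\log n)$ cardinality matchings and minimum cost flows. The flows have real costs, so the almost linear algorithms for integer costs~\cite{Flow,DetFlow,Wice} do not apply. We know of no published algorithm that is fast enough, and the second half of the paper supplies one.

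\subsection{Organization}
Section~\ref{sec:primer} collects the facts we need about blossoms. Section~\ref{sec:friction} presents the \Friction{} algorithm and proves Theorem~\ref{thm:main}, given the flow algorithm of Section~\ref{sec:flow}. Section~\ref{sec:concl} lists open problems.

\section{Duals and Blossoms}\label{sec:primer}

A \emph{dual} is a laminar family $\Omega$ of odd vertex sets that includes all singletons, with values $y:\Omega\to\mathbb R$. The other members of $\Omega$ are \emph{blossoms}, and the maximal members are \emph{roots}. The \emph{slack} of an edge is
\[
s(e)=c(e)-\sum_{S\in\Omega:\ e\in\delta(S)}y(S),
\]
and $e$ is \emph{tight} if $s(e)=0$. The \emph{root graph} $H$ is obtained from the tight edges by contracting the roots. For a blossom $B$, the graph $H_B$ is obtained from the tight edges inside $B$ by contracting the children of $B$. A graph is \emph{factor-critical} if deleting any one vertex leaves a graph with a perfect matching.

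\begin{property}\label{prop}
\emph{Feasibility:} $s(e)\ge0$ for every edge and $y(B)\ge0$ for every blossom. \emph{Criticality:} every $H_B$ is factor-critical.
\end{property}

Feasibility makes $\sum_S y(S)$ a lower bound on the optimum. Criticality implies that every blossom is connected by tight edges. By induction it also lets us \emph{expand} matchings. Take a partition of $V$ into members of $\Omega$, match some of the parts by tight edges, and choose a vertex in each unmatched part. This extends to a tight matching of $G$ that misses exactly the chosen vertices and has at most one edge in $\delta(S)$ for each $S\in\Omega$ contained in a part.

By the Gallai--Edmonds theorem~\cite{LP}, the nodes of $H$ missed by some maximum matching induce factor-critical components. To \emph{contract} is to add each such component with more than one node to $\Omega$, with value zero. This preserves Property~\ref{prop}. Afterwards the components form an independent set $D$ of $H$, their neighborhood $N(D)$ can be matched into $D$, and the remaining nodes have a perfect matching. A maximum matching of $H$ misses $|D|-|N(D)|$ nodes.

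\begin{theorem}[{\cite[Theorem 1.1]{OAI}}]\label{thm:mcm}
A maximum cardinality matching of a simple graph can be found in $(n+m)^{1+o(1)}$ time, with probability at least $2/3$.
\end{theorem}

One unweighted search verifies the answer and yields the components, so contraction takes $m^{1+o(1)}$ expected time.

\begin{lemma}\label{lem:finish}
If Property~\ref{prop} holds and $H$ has a matching that misses $k$ nodes, then an optimum perfect matching can be found in $(k+1)m^{1+o(1)}$ expected time.
\end{lemma}
\begin{proof}
Compute maximum matchings of $H$ and of all the $H_B$. An unweighted search decomposes each $H_B$ into nested odd cycles, and we give the new sets value zero. Expanding the matching now gives a state of Edmonds' algorithm with $k$ free vertices. Each of the $k/2$ remaining searches takes $O(m\log n)$ time on real weights; see~\cite{GMG} or~\cite[Theorem 5.1]{DPS}.
\end{proof}

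\section{The \Friction{} Algorithm}\label{sec:friction}

Let $L=\lceil\sqrt n\,\rceil$ and $\kappa(S)=|S|/L$. For a family $Y$ of sets, $\kappa(Y)$ is the sum over its members. The \emph{ascent program} has a variable $\Delta(S)$ for each $S\in\Omega$:
\begin{align*}
\text{maximize}\quad&\sum_{S\in\Omega}\Delta(S)-\sum_{\text{roots }S}\kappa(S)\,\Delta(S)^+\\
\text{subject to}\quad&\textstyle\sum_{S:\ e\in\delta(S)}\Delta(S)\le s(e)&&\text{for each edge $e$ between different roots,}\\
&\Delta(S)\le0&&\text{for each non-root $S$,}\\
&\Delta(B)\ge-y(B)&&\text{for each blossom $B$.}
\end{align*}
Edges inside a root can only gain slack, so $y'=y+\Delta$ is feasible. In particular the program is bounded. An optimum is \emph{normal} if $y'(B)=0$ whenever $\Delta(S)<0$ for some $S\subsetneq B$.

\begin{figure}[h]
\centering
\framebox{\begin{minipage}{5.9in}
\Friction$(G,c)$

\textbf{Initialization.} Let $\Omega$ consist of the singletons, each with value $\min_e c(e)/2$. Contract.

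Repeat $\lceil 2L\ln n\rceil$ times:
\begin{enumerate}\itemsep0pt
\item \textbf{Ascent.} Find a normal optimum $\Delta$ and set $y\leftarrow y+\Delta$.
\item \textbf{Dissolution.} While some root blossom has value zero, remove it from $\Omega$.
\item \textbf{Contraction.} Contract.
\end{enumerate}
\textbf{Completion.} Apply Lemma~\ref{lem:finish}.
\end{minipage}}
\end{figure}

The Ascent step relies on the following theorem, which is proved in Section~\ref{sec:flow}.

\begin{theorem}\label{thm:flow}
A feasible minimum cost flow problem with $m$ arcs, real costs, and integer bounds and demands of magnitude $m^{O(1)}$ can be solved in $m^{1+o(1)}$ expected time.
\end{theorem}

\subsection{Correctness}

\begin{lemma}
Each round preserves Property~\ref{prop}.
\end{lemma}
\begin{proof}
Feasibility was noted above. Suppose $\Delta(S)<0$ for some $S\subsetneq B$. By normality, $B$ and all its ancestors get value zero and are dissolved. So no slack changes inside a surviving blossom.
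\end{proof}

\begin{lemma}\label{lem:lp}
A normal optimum can be found in $m^{1+o(1)}$ expected time.
\end{lemma}
\begin{proof}
The slacks are computed in linear time from lowest common ancestors in $\Omega$. Let $p(S)=\sum_{T\supseteq S}\Delta(T)$, so that the constraint of an edge $uv$ reads $p(u)+p(v)\le s(uv)$. Take two copies $\Delta^1,\Delta^2$ of the variables, add their objectives, and replace this constraint by $p^1(u)+p^2(v)\le s(uv)$ and $p^2(u)+p^1(v)\le s(uv)$. By concavity, the average of the two halves of an optimum solves the ascent program.

Build a network with nodes $S^1,S^2$ for $S\in\Omega$, and a node $o$ that serves as both copies of the parent of every root. For $S$ with parent $B$, add arcs $B^1\to S^1$ and $S^2\to B^2$ of cost zero. Their bounds are $[1-\kappa(S),1]$ if $S$ is a root and $(-\infty,1]$ otherwise. If $S$ is a blossom, add parallel arcs of cost $y(S)$ and bounds $[0,\infty)$. For each edge $uv$ between roots, add arcs $u^1\to v^2$ and $v^1\to u^2$ of cost $s(uv)$ and bounds $[0,\infty)$. The dual of the minimum cost circulation problem maximizes
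\[
\sum_{\text{arcs }ab}\ \min_{f\text{ within the bounds of }ab} f\cdot\bigl(\operatorname{cost}(ab)+\pi(b)-\pi(a)\bigr).
\]
With $\pi(o)=0$, $\pi(S^1)=p^1(S)$, and $\pi(S^2)=-p^2(S)$, this is the doubled program.

At most one unit passes through each singleton, so some optimum circulation has all values in $[-n,n]$. Truncate the bounds accordingly, multiply them by $L$, and apply Theorem~\ref{thm:flow}. An optimal $\pi$ is given by the negated distances in the residual graph of the untruncated network, measured from a new source joined to every node at cost zero. To find these distances, use Theorem~\ref{thm:flow} to send one unit from the source to every node, and traverse the support of that flow.

To normalize $\Delta$, visit the blossoms $B$ in postorder. While $y'(B)>0$ and some $S\subsetneq B$ has $\Delta(S)<0$, take the first such $S$ in postorder. Raise $\Delta(S)$ and lower $\Delta(B)$ by $\min\{y'(B),-\Delta(S)\}$. This keeps $\Delta$ optimal. Since no proper subset of $S$ is negative, earlier blossoms stay normal. Each move finishes $B$ or resets $\Delta(S)$ to zero, so with linked lists the total time is linear.
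\end{proof}

\subsection{Running Time}

After a contraction define the \emph{regularized deficiency}
\[
\varphi=\max_{Y\subseteq D}\ \bigl(|Y|-|N(Y)|-\kappa(Y)\bigr).
\]
Then $0\le\varphi\le n$, and a maximum matching of $H$ misses at most $\varphi+n/L$ nodes.

\begin{lemma}\label{lem:random}
There is a random matching $M$ of $H$ that covers every node outside $D$, and misses each $T\in D$ with a probability $q(T)$ such that $\sum_{T}(q(T)-\kappa(T))^+\le\varphi$.
\end{lemma}
\begin{proof}
Ask for a fractional matching between $D$ and $N(D)$ with degree $(1-\kappa(T))^+$ at each $T\in D$. By max-flow min-cut, there is one whose total shortfall is at most $\varphi$. Augment it until it covers $N(D)$, which lowers no degree. Write the result as a convex combination of matchings, and add a perfect matching of the other nodes.
\end{proof}

\begin{lemma}\label{lem:progress}
If a round changes $\varphi$ to $\varphi'$, then $(1+1/L)\varphi'\le\varphi$.
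\end{lemma}
\begin{proof}
Unless called new, $\Omega$, $H$, $D$, and roots refer to the start of the round. Let $x\ge0$ be optimal multipliers for the edge constraints of the ascent program. They are supported on $y'$-tight edges between different roots. Optimality in the variable $\Delta(S)$ gives:
\begin{itemize}\itemsep0pt
\item[(a)] $x(\delta(S))\ge1-\kappa(S)$ if $S$ is a root, with equality if $\Delta(S)>0$;
\item[(b)] $x(\delta(S))\ge1$ if $\Delta(S)<0$;
\item[(c)] $x(\delta(S))\le1$ if $S$ is a singleton or $y'(S)>0$.
\end{itemize}
Let $Y$ attain $\varphi'$, and let $A$ be its neighborhood in the new root graph. Every $y'$-tight edge leaving a member of $Y$ enters a member of $A$. The members of $A$ were roots after Dissolution, so (c) applies to them. Call $C\in Y$ \emph{fresh} if it is not an old root, and let $k$ be the number of fresh members. By (a) and (c), the other members satisfy $\sum(1-\kappa(C))\le|A|$. Hence $\varphi'\le k$. It remains to prove that $\varphi'+k/L\le\varphi$.

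\medskip\noindent\emph{Cells.}
Call $T\in\Omega$ \emph{touched} if $\Delta(S)<0$ for some $S\subseteq T$. Split the roots into the set $R$ of those with $\Delta>0$, the set $W$ of touched ones, and the rest, $Z$. By normality $R\cap W=\emptyset$. A \emph{cell} is a maximal member of $\Omega$ with no touched child. The cells partition $V$. They are the roots in $R\cup Z$, a set $\Lambda$ of cells with $\Delta<0$, and the untouched cells inside touched roots, which we call \emph{debris}. No slack changes inside a cell. Every set properly containing a cell is dissolved, so each member of $A$ lies in a cell.

\medskip\noindent\emph{A random $y'$-tight matching of the cells.} We build it from three disjoint parts.

First, let $uv$ be an edge with $x_{uv}>0$ and with $u$ in a cell of $\Lambda$. Then $p(u)<0$ and $p(u)+p(v)=s(uv)\ge0$, so $v$ lies in a root of $R$. By (b) we can scale down these edges until each cell of $\Lambda$ has degree exactly one. By (a) each $T\in R$ has degree at most $1-\kappa(T)$. This bipartite fractional matching is the mean of a random matching of $\Lambda$ into $R$.

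Second, suppose a touched set $B$ contains $\lambda$ cells of $\Lambda$. Then the debris in $B$ has a matching that misses at most $\lambda-1$ cells. This is vacuous if $B\in\Lambda$. Otherwise let $B$ have $j\ge1$ touched children. Take a matching of $H_B$ that misses only one of them, and discard its edges at the other $j-1$. The remaining edges join untouched children and stay tight. At most $j-1$ untouched children are missed, and induction on the touched children proves the claim. In total we miss at most $|\Lambda|-|W|$ debris cells.

Third, take the matching $M$ of Lemma~\ref{lem:random} and keep its edges inside $Z$.

Let $q'(T)$ be the probability that cell $T$ is missed, and let $Q=R\cup(Z\cap D)$. Our matching never joins two cells of $Q$. We claim that
\begin{equation}\label{eq:excess}
\sum_{T\in Q}(q'(T)-\kappa(T))^+ +\sum_{\text{cells }T\notin Q}q'(T)\ \le\ \varphi .
\end{equation}
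Put $b(T)=(q(T)-\kappa(T))^+$, with $q=0$ outside $D$. Let $\mu$ be the expected number of edges of $M$ between $Z$ and $W$. All neighbors of $R$ in $H$ lie in $W$, so $\sum_{T\in R}(1-q(T))+\mu\le|W|$. It follows that $|R|-\kappa(R)-|W|+\mu\le b(R)$. The three parts contribute at most $|R|-\kappa(R)-|\Lambda|$, $|\Lambda|-|W|$, and $b(Z)+\mu$ to~\eqref{eq:excess}. The sum is at most $b(R)+b(Z)\le\varphi$.

\medskip\noindent\emph{Counting.}
Expand the matching to $G$. A cell is connected by $y'$-tight edges, and no such edge joins two members of $Y$. So a cell that is not contained in a member of $Y$ has a vertex outside all of them. If such a cell is missed, we leave that vertex free.

For $C\in Y$, let $\nu(C)$ be the expected number of free vertices in $C$ plus matching edges leaving $C$. Let $C_Q$ be the union of the cells of $Q$ contained in $C$. At most one matching edge leaves each member of $A$, so~\eqref{eq:excess} gives
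\[
\sum_{C\in Y}\bigl(\nu(C)-\kappa(C_Q)\bigr)\le|A|+\varphi .
\]
Since $C$ is odd, $\nu(C)\ge1$, and each term is at least $1-\kappa(C)$. Now let $C$ be fresh. If $C_Q\ne C$, then $\kappa(C_Q)\le\kappa(C)-1/L$. Otherwise $C$ is a union of at least three cells of $Q$. Each is odd and none is matched to another, so $\nu(C)\ge3$. In both cases the term is at least $1-\kappa(C)+1/L$. Summing yields $\varphi'+k/L\le\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each of the $O(\sqrt n\log n)$ rounds takes $m^{1+o(1)}$ expected time. By Lemma~\ref{lem:progress} we end with $\varphi\le1$, so $H$ has a matching that misses at most $1+\sqrt n$ nodes. Lemma~\ref{lem:finish} completes the proof.
\end{proof}

\section{Implementing the Flow Computation}\label{sec:flow}

We now prove Theorem~\ref{thm:flow}; notation starts afresh. We use a dual barrier method, as in~\cite{Dual}, and delete arcs once they are certified to be useless, as in Tardos' algorithm~\cite{Tardos}. Following Wice~\cite{Wice}, we repeatedly double the cost multiplier and compare each move with a short one in the $\ell_1$ norm weighted by the flows before the move. The difficulty is that real costs can require $\Omega(m)$ doublings, so an average doubling must cost only $m^{o(1)}$.

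\subsection{Slacks and Centering}

Shift the lower bounds to zero. Replace each arc $uv$ by a vertex whose supply is its capacity, with an uncapacitated arc to $v$ of the same cost and one to $u$ of cost zero, and adjust the demand of $u$. We must now minimize $c\cdot f$ over flows $f\ge0$ with net inflows $b$, where no vertex has both incoming and outgoing arcs. Let $m$ count the new arcs and assume it is large. Fix a power of two $U=m^{O(1)}$ with $U\ge100(m+\norm b_1)$, and put $P=U^4$ and $\zeta=U^{-10}$.

An arc is \emph{live} until it is deleted. Vectors are indexed by live arcs unless we say otherwise. A \emph{tension} is a vector $\nabla\pi$ with $(\nabla\pi)_{uv}=\pi(v)-\pi(u)$. For the analysis, fix an integral optimum $f^*$ and optimal reduced costs $\bar c$. Thus $\bar c\ge0$, $\bar c\cdot f^*=0$, and $\bar c-c$ is a tension.

\begin{theorem}[{\cite[Definition 5.2 and Theorem 5.4]{Dual}}]\label{thm:ds}
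For some $\gamma=m^{o(1)}$ there is a deterministic data structure for a graph with $O(m)$ edges, polynomially bounded capacities $k$, vertex weights $g$ with sum zero, and a potential $\pi$. In amortized time $\gamma$ it inserts or deletes an edge, moves weight between two vertices, or reads $\pi(v)$. It holds an implicit vertex set $S$ and outputs $g(S)$ and a number $\bar k\ge\norm{\nabla\mathbf 1_S}_k$ with
\[
g(S)/\bar k\ \le\ \gamma^{-1}\min_{\pi'}\ g\cdot\pi'/\norm{\nabla\pi'}_k .
\]
A \emph{toggle} adds a given amount, at most $1/\bar k$, to $\pi$ on $S$. For a fixed threshold $\theta\le1$, the structure reports each edge on which $k_e(\nabla\pi)_e$ has changed by $\theta$ since the edge was inserted or last reported. A toggle and its reports take amortized time $\gamma/\theta$.
\end{theorem}

A star of negligible capacity keeps the graph connected. All numbers given to the structure are polynomially bounded, and $O(\log m)$ bits of precision suffice for them. We may enlarge $\gamma$ to any $m^{o(1)}$ bound that is at least $\log m$. Set
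\[
J=\Bigl\lceil\sqrt{\log_\gamma m}\,\Bigr\rceil,\qquad K=\lceil U^{8/J}\rceil,\qquad \Lambda=(1000\gamma)^{2J+2},\qquad\Gamma=16\Lambda^2,\qquad\eps=\frac{c_0}{\gamma\Gamma},
\]
where $c_0$ is a small constant. Then $K,\Lambda,\Gamma,1/\eps=m^{o(1)}$.

Each arc has a \emph{slack} $\sigma_e\in\mathbb R$ and a \emph{trial flow} $x_e=1/\max\{\sigma_e,1/U\}$. Let $\psi(s)=-\ln s$ for $s\ge1/U$, extended to smaller $s$ with slope $-U$. Define
\[
\Psi=\sum_{\text{all }e}\bigl(f^*_e\sigma_e+\psi(\sigma_e)\bigr),
\]
where a deleted arc keeps its last slack. While the slacks are at most $m^{O(1)}$, every term is at least $-O(\log m)$. The slacks are \emph{centered} if
\begin{equation}\label{eq:centered}
|(x-f^*)\cdot h|\le\eps\norm h_x\quad\text{for every tension }h.
\end{equation}
The algorithm does not need $f^*$ for this, since $f^*\cdot\nabla\pi=b\cdot\pi$. Applying~\eqref{eq:centered} to single vertices shows that $x_e\le U/2$, and hence $\sigma_e=1/x_e$. By LP duality, \eqref{eq:centered} also yields a feasible flow $\bar x$ with $|\bar x_e-x_e|\le\eps x_e$ for all $e$.

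We store $\sigma$ as an explicit vector plus the tensions held by two copies of the data structure, one for \Center{} and one for the procedure \Jump{} below. An arc is \emph{refreshed} whenever either copy reports it: we read its slack and update its recorded flow $\tilde x_e$ in both copies. With $\theta=m^{-o(1)}$, this keeps $\tilde x$ within any prescribed relative error $m^{-o(1)}$ of $x$.

The procedure \Center{} uses capacities $\tilde x$ and the weights $g$ defined by $g\cdot\pi=(f^*-\tilde x)\cdot\nabla\pi$. Let $\xi=\eps/(2\gamma)$. While $g(S)/\bar k\le-\xi$, it toggles by $\xi/(4\bar k)$. It deletes every arc whose recorded slack exceeds $P$. A toggle has first-order effect at most $-\xi^2/4$ according to $\tilde x$, and second-order effect at most $\xi^2/12$. So it lowers $\Psi$ by $\Omega(\xi^2)$ and changes the vector $\ln x$ by $O(\xi)$ in $\ell_1$ norm. When \Center{} stops, the slacks are centered and all live slacks are at most $2P$. Its time is $m^{o(1)}$ per deletion and per unit drop in $\Psi$.

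\subsection{The Main Loop}

The loop needs two tools, which are proved in Sections~\ref{sec:jump} and~\ref{sec:forest}. For centered $\sigma$, let
\[
\Phi(z)=\sum_e\bigl(\psi(\sigma_e+z_e)-\psi(\sigma_e)+x_ez_e\bigr).
\]

\begin{lemma}\label{lem:jump}
Let $\sigma$ be centered, and let $d$ have $a\ge1$ nonzero entries, each of magnitude at most $6mP$. Suppose that some unknown $z^*$ differs from $d$ by a tension and has $\norm{z^*}_x,\Phi(z^*)\le G+\eps$. In amortized time $(a+G)m^{o(1)}$, the procedure $\Jump(d)$ adds to $\sigma$ a vector $z$ that differs from $d$ by a tension and satisfies
\[
\norm z_x\le\Gamma(a+G),\qquad\Phi(z)\le G+\eps\Gamma(a+G).
\]
\end{lemma}

\begin{lemma}\label{lem:forest}
Suppose arcs are deleted in nonempty batches. Suppose there are disjoint arc sets $E_1,E_2,\dots$, unknown but fixed in advance, with two properties. Each batch lies in the first two sets that still have live arcs, and each set is the first such set for $O(\log m)$ batches. Then in $m^{1+o(1)}$ expected total time we can explicitly maintain a vector $\hat c$ that differs from $c$ by a tension and vanishes on a spanning forest of the live graph.
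\end{lemma}

\begin{figure}[h]
\centering
\framebox{\begin{minipage}{5.9in}
Set $\sigma_e\leftarrow1/U$ for all $e$ and $t\leftarrow0$. Run \Center. Initialize Lemma~\ref{lem:forest} on the live arcs.

While $\hat c\ne0$:
\begin{enumerate}\itemsep0pt
\item Set $t\leftarrow\max\{2t,\ \zeta/\norm{\hat c}_\infty\}$.
\item Let $d$ be $t\hat c$, rounded toward zero to multiples of $\zeta$.
\item Run $\Jump(d)$ and then \Center. Pass the deleted arcs, if any, to Lemma~\ref{lem:forest} as one batch.
\end{enumerate}
Return any feasible integral flow on the live arcs, found by~\cite{DetFlow}.
\end{minipage}}
\end{figure}

We store $1/t$ rather than $t$, and keep the values $|\hat c_e|$ in a search tree. Each nonzero entry of $d$ is then found by binary search, without division. In iteration $i$, let $t_i$ be the multiplier, let $a_i\ge1$ be the support size of $d$, and let $G_i=t_i\,\bar c\cdot x$, with $x$ taken at the start of the iteration. Put $z^*=t_i\bar c+(d-t_i\hat c)$. The rounding term has entries of magnitude at most $\zeta$, and $\bar c\ge0$. So $z^*$ meets the hypothesis of Lemma~\ref{lem:jump} with $G=G_i$.

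Let $\omega_e$ be the least value of $c\cdot(f-f^*)$ over feasible integral flows $f$ of the whole network with $f_e\ge1$.

\begin{lemma}\label{lem:bounds}
Suppose no arc used by $f^*$ is deleted before iteration $i$. At the start of that iteration, $\norm{t_i\hat c}_\infty\le6mP$ and $G_i\le U\norm{t_i\hat c}_\infty$, and every live arc has $t_i\omega_e\le W:=24mP^2U^2$. An arc is in the support of $d$ for $O(\log m)$ iterations between changes of $\hat c_e$, so $\sum_{j\le i}a_j\le m^{2+o(1)}$.
\end{lemma}
\begin{proof}
We use induction on $i$. Up to a tension, $\sigma$ equals $1/U+(\sum_{j<i}t_j)\,c$ plus rounding errors of at most $m^3\zeta$ per arc. Each $\hat c_e$ is zero or the signed cost of a cycle, and live slacks lie in $[0,2P]$. Hence $t_{i-1}|\hat c_e|\le3mP$, which gives the first claim. The last claim follows because $t$ at least doubles and there are at most $m$ batches.

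Next, $t_i\,\bar c\cdot\bar x=t_i\,\hat c\cdot(\bar x-f^*)\le U\norm{t_i\hat c}_\infty/2$, which bounds $G_i$. Finally, write $\bar x$ as a convex combination of integral flows. Since $\bar x_e\ge1/(4P)$, the flows using $e$ have total weight at least $1/(4PU)$. This bounds $\omega_e$.
\end{proof}

In particular the slacks remain polynomially bounded, and $G_i\le1$ unless $t_i=2t_{i-1}$. The next lemma says that the jumps pay for themselves.

\begin{lemma}\label{lem:amort}
Suppose no arc used by $f^*$ is deleted before iteration $k$. Then $\sum_{i\le k}G_i$, and the total increase in $\Psi$ caused by the first $k$ jumps, are both $O(\gamma m\log m+\sum_{i\le k}a_i)$.
\end{lemma}
\begin{proof}
Jump $i$ changes $\Psi$ by $(f^*-x)\cdot z+\Phi(z)$. We have $(f^*-x)\cdot z^*\le-G_i+\eps$, and~\eqref{eq:centered} applies to $z-z^*$. By Lemma~\ref{lem:jump}, the change is at most
\[
\lambda_i:=5\eps\Gamma(a_i+G_i).
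\]
For $i<k$, let $Q_i$ be $\lambda_i$ plus the net drop of $\Psi$ in iteration $i$. It is at least the drop during \Center. As $\Psi$ starts at $O(m\log m)$ and stays above $-O(m\log m)$,
\begin{equation}\label{eq:Q}
\textstyle\sum_{i<k}Q_i\le O(m\log m)+\sum_{i<k}\lambda_i .
\end{equation}

Let $\sigma',x'$ be the values at the end of iteration $i$, and restrict all vectors to the arcs that are live then. Put $h=\sigma'-\sigma$ and $r_e=x'_e/x_e$, so that $x'_eh_e=1-r_e$. The vector $h-z^*$ is a tension, so~\eqref{eq:centered} at $\sigma'$ gives
\begin{align*}
(1-\eps)\,t_i\,\bar c\cdot x'&\le(x'-f^*)\cdot h+\eps\norm h_{x'}+2\eps\\
&=\sum_e(-f^*_eh_e-\ln r_e)+\sum_e\bigl(\eps|1-r_e|-(r_e-1-\ln r_e)\bigr)+2\eps .
\end{align*}
The first sum is the drop of $\Psi$ on these arcs. Each of the $n_i$ arcs deleted in the iteration went from slack at most $2P$ to slack above $P$, so its term rose by less than one. Thus the first sum is at most $Q_i+n_i$. Each term of the second sum is at most $2\eps\min\{1,|\ln r_e|\}$. Treating the jump and the toggles separately, we get
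\[
\sum_e\min\{1,|\ln r_e|\}\le2\norm z_x+O(Q_i/\xi).
\]
Therefore $G_{i+1}\le1+O(\gamma Q_i+\lambda_i+n_i)$. Sum this over $i$ and use~\eqref{eq:Q}. The resulting term $O(\gamma\eps\Gamma)\sum(a_i+G_i)$ is at most $\frac12\sum(a_i+G_i)$ when $c_0$ is small, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:safe}
No arc used by $f^*$ is ever deleted. An arc deleted in iteration $i$ has $\omega_e\ge1/t_i$.
\end{lemma}
\begin{proof}
Let $f$ be a feasible integral flow with $c\cdot(f-f^*)<1/t_i$; one such flow is $f^*$. Suppose that an arc $e$ used by $f$ or $f^*$ is deleted by the end of iteration $i$, and consider the first such moment. By Lemmas~\ref{lem:bounds} and~\ref{lem:amort}, $\Psi\le m^3$. Replacing $f^*$ by $f$ in $\Psi$ adds $\sigma\cdot(f-f^*)$. This is at most $4$, by the expression for $\sigma$ in the proof of Lemma~\ref{lem:bounds}. But in one of the two sums the term of $e$ is at least $P-O(\log m)$, and every other term is at least $-O(\log m)$. This is a contradiction.
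\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
At termination all feasible flows on the live arcs have the same cost, and $f^*$ is one of them. So the output is optimal.

To apply Lemma~\ref{lem:forest}, consider the arcs with $\omega_e>0$ that survive the first \Center. Let $E_1$ consist of those within a factor $W$ of the largest $\omega_e$. Define $E_2$ from the rest in the same way, and so on. In iteration $i$ all live arcs have $\omega_e\le W/t_i$ and all deleted arcs have $\omega_e\ge1/t_i$. So a batch lies in the first two live sets. If $E_j$ is the first live set at a nonempty batch, then $t_i$ lies in a range of ratio $W^2$ determined by $E_j$. This happens $O(\log m)$ times.

Hence $\hat c$ undergoes $m^{1+o(1)}$ entry changes in expectation, and $\mathbb E\sum a_i=m^{1+o(1)}$ by Lemma~\ref{lem:bounds}. Lemma~\ref{lem:amort} now bounds the time of all calls to \Jump{} and the total drop of $\Psi$ in all calls to \Center.
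\end{proof}

\subsection{The Procedure \Jump}\label{sec:jump}

Let $X$ be the support of $d$, and let $\norm z_\circ=\sum_{e\notin X}x_e|z_e|$. Throughout, $x$ is the trial flow at the start of the jump. The value $\Phi(d)$ may be polynomially large, so we approach $\Phi$ through $2J+1$ \emph{stages}. For $-J\le j\le J$ put
\[
\alpha_e=\min\{1,K^j\}x_e,\qquad\beta_e=\min\{U,2K^jx_e\},\qquad w_e(s)=\frac1{\max\{1/\beta_e,\ 1/\alpha_e+s\}},
\]
\[
\Phi_j(z)=\sum_e\int_0^{z_e}(\alpha_e-w_e(s))\,ds .
\]
Each summand is convex and nonnegative, $1/w_e$ is $1$-Lipschitz, and $\beta_e\ge2\alpha_e$. Comparing integrands gives $\Phi_j\le\Phi_{j+1}\le2K^2\Phi_j$. Since $K^J\ge U^8$, we have $\Phi_J=\Phi$ and $\Phi_{-J}(d)\le1$. Each summand is at least $\alpha_e|z_e|/2-1$, so
\begin{equation}\label{eq:alpha}
\norm z_\alpha\le\norm z_\circ+2\Phi_j(z)+2a .
\end{equation}

A stage is a Frank--Wolfe iteration~\cite{FW}. What matters is that its output grows in length by a factor that depends on neither $K$ nor $\eps$.

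\begin{lemma}\label{lem:stage}
Let $z^0$ differ from $d$ by a tension. Let $\rho\ge a$, $\norm{z^0}_\circ\le\rho$, and $\Phi_j(z^0)\le K^2\rho$. In time $\rho\,m^{o(1)}$ we can add a tension to $z^0$ so that the result $z$ has $\norm z_\circ\le1000\gamma\rho$ and $\Phi_j(z)\le2K^2\rho$. If $\rho\ge G+1$, then also $\Phi_j(z)\le G+2\eps\rho$.
\end{lemma}
\begin{proof}
Put $B=2000\gamma K^2\rho$, $\eta=c_1\eps\rho/(\gamma B)^2$, and $\delta=\eta\gamma B$, where $c_1$ is a small constant. Starting at $z=z^0$, we take $T=\lceil\eta^{-1}\ln(2K^2/\eps)\rceil$ steps.

Write $w_e=w_e(z_e)$, and let $\ell=\alpha-w$ be the gradient of $\Phi_j$. Give the data structure the functional $h\mapsto\ell\cdot h$ and the capacities
\[
k_e=\max\{x_e\mathbf 1[e\notin X],\ w_e\rho/B\},
\]
with $w$ and $k$ recorded to relative error $O(\delta)$. Let $v=(300\gamma\rho/\bar k)\nabla\mathbf 1_S$. Then $\norm v_\circ\le600\gamma\rho$ and $\norm v_w\le600\gamma B$, and
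\begin{equation}\label{eq:oracle}
\ell\cdot v\le\ell\cdot v^*+O(\delta\gamma B)\qquad\text{for every tension $v^*$ with }\norm{v^*}_k\le150\rho .
\end{equation}
The step is $z\leftarrow z+\eta(u+v)$, where $u=z^0-z$. So $z-z^0$ is always a convex combination of zero and the vectors $v$, which proves the length bound.

Let $y=z^0$, or let $y=z^*$ if $\rho\ge G+1$. We show that a step changes $\Phi_j$ by at most
\begin{equation}\label{eq:step}
\eta\bigl(\Phi_j(y)-\Phi_j(z)+\eps\rho/2\bigr).
\end{equation}
With $y=z^0$ this keeps $\Phi_j(z)\le2K^2\rho$. With $y=z^*$ it gives the last claim after $T$ steps.

By~\eqref{eq:alpha} and induction, $\norm{y-z}_\alpha\le B$. Convexity of the summands gives $\sum w_e(z_e-y_e)^+\le\Phi_j(y)+\norm{y-z}_\alpha\le2B$. Hence
\begin{equation}\label{eq:slope}
-B\ \le\ \ell\cdot(y-z)+\norm{y-z}_w\ \le\ 5B .
\end{equation}

\emph{Case 1: $\norm u_w\le40B$.} The step has $w$-norm $O(\delta)$. Its second-order effect and the error from~\eqref{eq:oracle} total $O(\delta^2)\le\eta\eps\rho/2$. So it suffices to find an admissible $v^*$ with $\ell\cdot(u+v^*)\le\Phi_j(y)-\Phi_j(z)$. For $y=z^0$ take $v^*=0$. For $y=z^*$ put $A=\norm{z^*-z}_w$. If $A\le100B$, take $v^*=z^*-z^0$, which has $\norm{v^*}_k\le142\rho$, and use convexity. If $A>100B$, take $v^*=(100B/A)(z^*-z^0)$. Again $\norm{v^*}_k\le142\rho$, and~\eqref{eq:slope} gives $\ell\cdot(u+v^*)\le5B-50B\le-\Phi_j(z)$.

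\emph{Case 2: $\norm u_w>40B$.} Adding $\eta v$ raises $\Phi_j$ by at most $O(\delta^2)\le\eta B$ and changes $w$ by factors $1\pm O(\delta)$. A displacement $h>-1/w_e$ changes a summand by at most $\alpha_eh-\ln(1+w_eh)$. Put $\Xi=\sum_e\ln(1+\eta w_eu_e^+/2)$. The negative entries of $u$ have $w$-norm at most $2B$, so the whole step changes $\Phi_j$ by at most $5\eta B-\Xi$. Also $\Xi\ge\ln(1+19\eta B)\ge15\eta B$. The change is thus at most $-2\Xi/3\le-\eta\Phi_j(z)$, which implies~\eqref{eq:step}.

\emph{Implementation.} After $\tau$ steps we represent $z$ as $z^0+\mu_\tau\nabla(\pi-\pi^0)$, where $\pi^0$ is the potential at the start of the stage and $\mu_\tau=(1-\eta)^{\tau-T}$. A step is then a single toggle. Moreover $\mu_0=m^{o(1)}$ and $\mu_T=1$, so the stage ends with its result stored in $\pi$. Potentials from the start of the stage and of the jump are read from two duplicates of the deterministic structure, which receive its operations with a delay.

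We take the threshold $\theta=\delta\rho/(B\mu_0)$, which is $m^{-o(1)}$ and independent of $\rho$ up to a constant factor. An arc outside $X$ that has not been reported during the jump has $x_e|z_e|=O(\delta)$. It keeps capacity $\tilde x_e$ and gradient zero. The other arcs are \emph{explicit}. An explicit arc is refreshed at the start and end of a stage, when it is reported, and when the decay of $\mu$ has moved $z_e$ by $\delta/w_e$. The last kind of refresh is scheduled in a heap, and its amortized number per step is $O((\Xi+\eta B)/\delta)$. In Case 1 we have $\Xi=O(\eta B)$. In Case 2, $\Xi$ is paid for by the drop in $\Phi_j$, and by~\eqref{eq:step} these drops total $O(B+T\eta B)$. Since $T=\rho\,m^{o(1)}$, and $\rho$ grows geometrically from one stage of a jump to the next, the time bound follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:jump}]
Start with $z=d$ and the guess $R=8a$. Run the stages $j=-J,\dots,J$ in order, with $\rho=R(1000\gamma)^{j+J}$. After each stage, test whether the explicit arcs contribute at most $R/2$ to $\Phi_j(z)$. The other arcs contribute $O(\delta)\norm z_\circ\le R/10$. If the test passes, then $\Phi_j(z)\le0.6R$ and the hypothesis of the next stage holds. If it fails, multiply $R$ by $\Lambda$ and restart at stage $-J$ from the current $z$. The hypothesis holds then too, because $\Phi_{-J}\le\Phi_j$.

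All tests pass once $R\ge4(G+1)$, so the last guess is at most $8\Lambda(a+G)$. This bounds the time, and~\eqref{eq:alpha} gives $\norm z_x\le2\Lambda R\le\Gamma(a+G)$. If $R\ge G+1$, then $\Phi(z)\le G+2\eps\Lambda R$. Otherwise $\Phi(z)\le0.6R\le R-1<G$.
\end{proof}

\subsection{Keeping the Costs Sparse}\label{sec:forest}

It remains to prove Lemma~\ref{lem:forest}. Arc directions play no role here. The \emph{load} of an edge of a spanning forest is the total weight of the edges crossing its fundamental cut. Edges outside the forest have load zero. The next lemma adapts constructions of R\"acke~\cite{Racke} and M\k{a}dry~\cite{Madry}. We include a proof because we need a forest made of actual edges.

\begin{lemma}\label{lem:tree}
Given a multigraph with $M\le m$ unit-weight edges, we can sample in $M\cdot m^{o(1)}$ expected time a spanning forest in which every edge has expected load $m^{o(1)}$.
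\end{lemma}
\begin{proof}
We may assume the graph is connected. For the recursion we allow polynomially bounded weights $w\ge1$, and we bound the \emph{relative} load, which is the load divided by the edge's own weight. Let $q=2^{\sqrt{\log m}}$, and let $\tilde O$ hide powers of $\log m$.

For a distribution $p$ on the edges, give edge $e$ length $(p_e+1/M)/w_e$ and multiplicity $\lceil Mp_e\rceil+1$. A spanning tree of average stretch $\tilde O(1)$ can be found in $\tilde O(M)$ time~\cite{AN}. Its relative loads $r$ satisfy $\sum_e(p_e+1/M)r_e=\tilde O(1)$. So it has $\tilde O(M/q)$ \emph{heavy} edges, meaning edges with $r_e>q$. Build $\lceil q\ln m\rceil$ such trees in turn, with $p_e$ proportional to $\exp(\sum r_e/q)$, where the sum is over the earlier trees in which $e$ is not heavy. Pick one of the trees at random. By the usual multiplicative weights bound, every edge has $\mathbb E\bigl[r_e\mathbf 1[e\text{ not heavy}]\bigr]=\tilde O(1)$.

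Mark one arbitrary vertex, the ends of the heavy edges, and the branch vertices of the subtree that these span. The marks cut that subtree into paths. Delete an edge of least load from each path. This leaves a forest $F$ with no heavy edges and $1+\tilde O(M/q)$ trees, each containing one mark. For $e\in F$, let $S_e$ be the unmarked side of $e$ in its tree. The only edges of the spanning tree that leave $S_e$ are $e$ and at most one deleted edge, whose load is no larger. Hence $\mathbb E[w(\delta(S_e))]=\tilde O(w_e)$, counting zero when $e\notin F$.

Contract $F$ and sparsify~\cite{BK}. This gives a reweighted subgraph with $\tilde O(M/q)$ edges that preserves each weight in expectation, and preserves all cuts within a factor two with high probability. Resample if it is disconnected or exceeds its size or total weight bound. Other failures add a negligible amount to the expected loads. Recursively sample a tree $F'$ of the sparsifier, and return $F\cup F'$.

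An edge whose tree path uses $e\in F$ either lies in $\delta(S_e)$ or has its path use an edge of $F'\cap\delta(S_e)$. So one level of recursion multiplies the bound on expected relative loads by $\tilde O(1)$. There are $O(\sqrt{\log m})$ levels.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:forest}]
Assume that $\gamma$ bounds the loads in Lemma~\ref{lem:tree}. For $0\le i\le J$, divide the batches into \emph{$i$-epochs} of $K^{J-i}$ batches each. We keep forests $F_0,\dots,F_J$, from which deleted arcs are removed, and write $F_{<i}$ and $F_{\le i}$ for their unions. We also keep lists $X_i$ such that $X_i$ contains every live arc joining different trees of $F_{<i}$. The list $X_0$ contains all arcs.

At the start of an $i$-epoch, taking smaller $i$ first, contract the trees of $F_{<i}$. Let $F_i$ be a fresh sample from Lemma~\ref{lem:tree} for the live arcs of $X_i$. Make $\hat c$ vanish on $F_i$ by adding a tension whose potential is constant on each contracted tree. This changes only arcs of $X_i$. Then empty $X_{i+1}$. During the epoch, append to $X_{i+1}$ every arc appended to $X_i$, and every arc of $X_i$ whose ends become separated in $F_{\le i}$. Since a $J$-epoch is one batch, $F_{\le J}$ is a spanning forest between batches.

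To detect separations, store $F_{\le i}$ in Euler tour trees with the ends of the arcs of $X_i$ marked, and after each split scan the side with fewer marks. An $i$-epoch then costs $m^{o(1)}$ per arc of $X_i$ and per deletion. Let $N_i$ be the expected total number of insertions into $X_i$. The expected total time is $Km^{o(1)}\sum_iN_i$. As $N_0\le m$, it suffices to show that $N_{i+1}=O(\gamma\log^2m)N_i$.

Fix the history before $F_i$ is sampled. Let $Y$ consist of the live arcs in the first $2K^{J-i}$ live sets $E_j$. Then $Y$ is determined by the history, contains every arc deleted during this epoch, and is entirely deleted within $O(\log m)$ $i$-epochs, unless the process stops first. Removing $Y$ would split each tree of $F_{<i}$ into pieces. Call the piece with the most ends of arcs of $X_i$ its \emph{main} piece. A live arc of $X_i$ is \emph{bad} if it is in $Y$ or has an end outside the main pieces.

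Suppose an arc of $X_i$ is not bad, and its path in $F_i$ contains no bad arc. Then its ends stay connected throughout the epoch. The bad arcs are determined before $F_i$ is sampled, so the expected number of separated arcs is at most $1+\gamma$ times the number of bad arcs.

Finally, we count the bad arcs over one $(i-1)$-epoch, during which $X_i$ only grows and $F_{<i}$ only shrinks. An arc is in $Y$ for $O(\log m)$ $i$-epochs. To count the ends outside main pieces, weigh each piece by the ends in the \emph{final} list $X_i$ and choose the main pieces by this weight. This can only increase the count. Whenever an end is counted, the weight of its tree halves within the next $O(\log m)$ $i$-epochs. So each end is counted $O(\log^2m)$ times, as required.
\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that real-weighted matching in general graphs takes $m^{1+o(1)}\sqrt n$ expected time. The factor $\sqrt n$ comes from balancing the rounds of \Friction{} against the final Edmonds searches; every subroutine runs in almost linear time. Three questions remain.
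\begin{itemize}
\item Lemma~\ref{lem:progress} credits each fresh component with a single vertex. Is there an ascent step, still solvable by flows, that forces these components to grow geometrically?
\item Randomness enters only through Theorem~\ref{thm:mcm} and Lemma~\ref{lem:tree}. Can the same bound be achieved deterministically?
\item Can the factor $m^{o(1)}$ be reduced to a polylogarithm by a purely combinatorial algorithm?
\end{itemize}

\end{document}
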